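\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Ball{\mathbb{B}}
\def\S{\mathbf{S}}
\def\zero{{\bf 0}}
\def\conv{\operatorname{conv}}
\def\cara{Carath\'eodory}

\title[Sierksma's bound is asymptotically correct]{Sierksma's bound on the number of Tverberg partitions is asymptotically correct}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given $(r-1)(d+1)+1$ points in $\R^d$, a {\em Tverberg partition} divides them into $r$ parts whose convex hulls have a common point. Tverberg's theorem asserts that such a partition exists, and Sierksma conjectured in 1979 that there are at least $((r-1)!)^d$ of them. The known lower bounds are roughly the square root of this number. We show that the minimum number of Tverberg partitions is $((1+o(1))\,r/e)^{d(r-1)}$ as $r\to\infty$, uniformly in $d$, as the conjecture predicts. When $r$ is a prime power we reach Sierksma's number up to a factor $(r/2)^{(d+1)/2}$, even for continuous maps. The exact inequality is not proved. The bounds come from a colourful {\cara} theorem which provides a probability distribution of large entropy on the colourful simplices containing the origin. In addition, we obtain a nearly optimal lower bound on the number of fair splittings of a necklace.
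\end{abstract}
\maketitle

\section{Counting Tverberg partitions}
Given integers $d\geq 1$ and $r\geq 2$, let $N=(r-1)(d+1)$ and let $f$ be a continuous map from the $N$-simplex to $\R^d$. A {\em Tverberg partition} of $f$ is an unordered partition of the $N+1$ vertices into $r$ parts such that the images of the $r$ corresponding faces have a common point. We write $T(f)$ for the number of Tverberg partitions of $f$. An affine $f$ is the same thing as a family of $N+1$ points in $\R^d$, and we write $T(d,r)$ for the minimum of $T(f)$ over all affine $f$.

\begin{theorem}[\cite{Tve66,BSS81,Oza87,Vol96}]\label{thmT}
If $f$ is affine, or if $r$ is a prime power, then $T(f)\geq 1$.
\end{theorem}

\noindent
Placing $r-1$ points near each vertex of a simplex and one point at its centre shows that $T(d,r)\leq((r-1)!)^d$. Sierksma~\cite{Sie79} conjectured that equality holds. Apart from the cases $r=2$ and $d=1$, equality has been established for $(d,r)=(2,3)$, see~\cite{Hel08a,Sob26}. Hell~\cite{Hel08b} proved that $T(d,r)\geq(r-d)!$ for $r\geq d$. Bounds growing with $d$ were obtained by Vu\'ci\'c and \v{Z}ivaljevi\'c~\cite{VZ93} for primes, by Hell~\cite{Hel07} for prime powers, and recently by M.~and P.~Blagojevi\'c~\cite{BB26} for all $r$.

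\begin{theorem}[\cite{VZ93,Hel07,BB26}]\label{thmVZ}
Let $r=kq+s\geq 3$, where $q=p^\alpha$ is a prime power, $k\geq 1$ and $s\geq 0$. If $f$ is affine, or if $r=q$, then
$$T(f)\geq\frac{q}{r!}\left(\frac{q}{\alpha+1}\right)^{\lceil(r-1-2s)(d+1)/2\rceil}.$$
\end{theorem}

\noindent
For large $r$ and $d$, the logarithm of this bound is about half the logarithm of Sierksma's number. We close this gap and determine the asymptotic value of $T(d,r)$.

\begin{theorem}\label{thmAsym}
There is an absolute constant $r_0$ such that, for all $r\geq r_0$ and all $d\geq 1$,
$$((r-1)!)^d\;r^{-(d+1)(r^{0.525}+1)}\;\leq\;T(d,r)\;\leq\;((r-1)!)^d.$$
In particular, $T(d,r)^{1/(d(r-1))}=(1+o(1))\,r/e$ as $r\to\infty$, uniformly in $d$.
\end{theorem}

\noindent
The underlying estimates hold for every $r$. They involve the constant
$$\beta_q=\frac{(q-1)^{q-1}}{q^{q-2}}=q\left(1-\frac1q\right)^{q-1},$$
which satisfies $\beta_q\geq 1$ and $\beta_q>q/e$. For prime powers and fixed $d$, the loss with respect to the conjecture is only polynomial in $r$.

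\begin{theorem}\label{thmPP}
If $r$ is a prime power, then every continuous $f$ satisfies
$$T(f)\;\geq\;\frac{\beta_r^{\,N}}{(r-1)!}\;\geq\;\left(\frac2r\right)^{(d+1)/2}((r-1)!)^d.$$
\end{theorem}

\begin{theorem}\label{thmAff}
Let $r=kq+s$, where $q$ is a prime power, $k\geq 1$ and $s\geq 0$. Then
$$T(d,r)\;\geq\;\frac{1}{r!}\,\beta_q^{\,(r-1-s)(d+1)+1}.$$
For $k=1$, the right-hand side is at least $((r-1)!)^d\,r^{-(s+1)(d+1)}$.
\end{theorem}

\noindent
As $\beta_q^2>q/2$ for $q\geq 3$, the exponential rate in $d$ given by Theorem~\ref{thmVZ} is improved for every $r\geq 3$. Table~\ref{tab} lists the first values. Its entry $4.23$ comes from a refinement of Theorem~\ref{thmVZ} also given in~\cite{BB26}.

\begin{table}[htb]
\begin{tabular}{lccccc}
\toprule
$r$ & $3$ & $4$ & $5$ & $6$ & $7$\\
\midrule
\cite{VZ93,Hel07,BB26} & $1.50$ & $1.54$ & $6.25$ & $4.23$ & $42.9$\\
Theorems~\ref{thmPP} and~\ref{thmAff} & $1.78$ & $4.81$ & $17.6$ & $17.6$ & $457.6$\\
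Sierksma's $(r-1)!$ & $2$ & $6$ & $24$ & $120$ & $720$\\
\bottomrule
\end{tabular}
\medskip
\caption{Rounded values of the base of the exponential in $d$.}
\label{tab}
\end{table}

\noindent
Theorems~\ref{thmPP} and~\ref{thmAff} are derived from a colourful {\cara} theorem. Consider $n\geq 2$ colours, each having $r$ points labelled by $[r]=\{1,\ldots,r\}$. A choice of one point of each colour is a word $B\in[r]^n$. Let $X$ be the set of nonnegative $n\times r$ matrices with total sum $1$ and at most one nonzero entry in each row. It is the union of the {\em colourful simplices} $X_B$, where $X_B$ consists of the matrices supported on the entries $(i,B_i)$.

Let $Y$ be the polytope of nonnegative $n\times r$ matrices with all row sums equal to $1$. Its vertices are the $0/1$ matrices $e_B$ having their ones at the entries $(i,B_i)$. A probability distribution $P$ on $[r]^n$ has a {\em marginal} $\sum_BP(B)e_B\in Y$ and an entropy $H(P)=-\sum_BP(B)\log P(B)$. For $\mu\in Y$ and $0\leq\theta\leq 1$, set
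$$h_\theta(\mu)=\sum_{i,g}\Big(-\mu_{ig}\log\mu_{ig}+\theta\,(1-\mu_{ig})\log(1-\mu_{ig})\Big),$$
with natural logarithms and $0\log 0=0$. A group permuting $[r]$ acts on $X$ and on $Y$ by permuting the columns.

\begin{theorem}\label{thmCol}
Let $G$ be an elementary abelian $p$-group which permutes $[r]$ and acts orthogonally on $\R^{n-1}$. Let $\varphi:X\to\R^{n-1}$ be continuous and equivariant, and let $A=\{B\in[r]^n:\zero\in\varphi(X_B)\}$. Assume that one of the following holds.
\begin{itemize}
\item[(a)] No nonzero vector of $\R^{n-1}$ is fixed by $G$.
\item[(b)] $\varphi(\lambda)=\sum_{i,g}\lambda_{ig}u_{ig}$, where $\zero\in\conv(u_{i1},\ldots,u_{ir})$ for $i=1,\ldots,n$.
\end{itemize}
Then there is a probability distribution $P$ on $A$ whose marginal $\mu$ is fixed by $G$ and satisfies $H(P)\geq h_{1-1/n}(\mu)$. In particular, $\log|A|\geq h_{1-1/n}(\mu)$.
\end{theorem}

\noindent
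For the trivial group, case (b) contains B\'ar\'any's colourful {\cara} theorem~\cite{Bar82}. To generalize that theorem, Meunier and Deza~\cite{MD13} build a cycle of transversals inside a half-space meeting every colour and conclude by a parity argument. They also show, by restricting to two points per colour, that any condition giving one colourful simplex containing $\zero$ gives $r$ of them. Half-spaces meeting every colour also appear in our proof, and we pass from existence to counting by working in all subconfigurations with at least two points per colour, see Remark~\ref{remMD}.

Several other ingredients are borrowed. The function $h_1$ is the Bethe entropy associated with Schrijver's permanent inequality~\cite{Sch98,Gur11,Von13}, and $\beta_r$ is Schrijver's constant for perfect matchings in $r$-regular bipartite graphs. Getting connectivity from a bound on Morse indices goes back to Andreotti and Frankel~\cite{AF59}. The idea of treating affine maps beyond prime powers by means of a group with several orbits on the labels, and of the half-spaces defined by its fixed vectors, is due to M.~and P.~Blagojevi\'c~\cite{BB26}. The main new step is the index bound of Lemma~\ref{lemIndex}, together with its use in Lemma~\ref{lemPush}.

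\section{Proofs}
\subsection{Proof of Theorem~\ref{thmCol}}
A face of $Y$ is given by nonempty sets $V_1,\ldots,V_n\subseteq[r]$, and consists of the matrices whose $i$th row is supported on $V_i$. We call the face {\em thick} if $|V_i|\geq 2$ for all $i$. Let $Y_0$ be the union of the other faces, that is, the set of matrices of $Y$ having an entry equal to $1$. Then $Y\setminus Y_0$ is the disjoint union of the relative interiors of the thick faces.

Fix an integer $M\geq 2$ and put $\theta=1-\frac1n+\frac1{Mn}$. Writing $A^c=[r]^n\setminus A$, define
\begin{gather*}
\Psi(\mu)=\max\{H(P)-M\,P(A^c):\ P\mbox{ has marginal }\mu\},\\
\Phi=\Psi-h_\theta,\qquad U=\{\mu\in Y:\Phi(\mu)<-1/M\}.
\end{gather*}
The function $\Psi$ is concave, and it is upper semicontinuous by compactness. As $Y$ is a polytope, $\Psi$ is continuous~\cite[Theorem 10.2]{Roc70}. The sets $A$, $U$ and $Y_0$ are invariant under $G$. Our aim is to show that $U$ cannot contain all the points of $Y$ fixed by $G$.

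We need five lemmas. The first is due to Vontobel~\cite{Von13}, and we include its short proof.

\begin{lemma}\label{lemConc}
For $0\leq\theta\leq1$, the contribution of each row to $h_\theta$ is a concave function of that row.
\end{lemma}
\begin{proof}
By continuity, it is enough to check that
$$\sum_g\xi_g^2\left(\frac1{x_g}-\frac{\theta}{1-x_g}\right)\geq 0$$
whenever $0<x_g<1$, $\sum_gx_g=1$ and $\sum_g\xi_g=0$. We may take $\theta=1$. If all $x_g\leq 1/2$, every term is nonnegative, so assume $x_1>1/2$. Let $\kappa(t)=t(1-t)/(1-2t)$ for $0<t<1/2$. The coefficient of $\xi_g^2$ is $1/\kappa(x_g)$ for $g\neq 1$, and that of $\xi_1^2$ is $-1/\kappa(1-x_1)$. Since $\kappa(t)/t$ is increasing, $\sum_{g\neq1}\kappa(x_g)\leq\kappa(1-x_1)$. The Cauchy--Schwarz inequality now gives
$$\xi_1^2=\Big(\sum_{g\neq1}\xi_g\Big)^2\leq\kappa(1-x_1)\sum_{g\neq1}\frac{\xi_g^2}{\kappa(x_g)}.\qedhere$$
\end{proof}

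\begin{lemma}\label{lemIndex}
On the relative interior of a thick face, $\Phi$ is smooth, and at each point its Hessian is negative definite on some subspace of dimension $n$.
\end{lemma}
\begin{proof}
Let the face $F$ be given by $V_1,\ldots,V_n$, and let $L$ be the linear space parallel to it. Its dimension is $m=\sum_i(|V_i|-1)\geq n$. Put $\omega_B=1$ for $B\in A$ and $\omega_B=e^{-M}$ otherwise. For $y\in L$, consider the distribution
$$P_y(B)=\omega_B\exp\big(\langle y,e_B\rangle-\Lambda(y)\big),\qquad B\in V_1\times\cdots\times V_n,$$
where $\Lambda(y)$ normalizes the sum. We recall a standard fact on exponential families~\cite[Section 3]{WJ08}: the map sending $y$ to the marginal $\mu$ of $P_y$ is a diffeomorphism from $L$ onto the relative interior of $F$. Its derivative is the covariance operator $C$ of $e_B$ under $P_y$, which is positive definite on $L$.

Any distribution $P$ with this marginal $\mu$ is supported on $V_1\times\cdots\times V_n$ and satisfies
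$$H(P)-M\,P(A^c)=\Lambda(y)-\langle y,\mu\rangle-\sum_BP(B)\log\frac{P(B)}{P_y(B)}.$$
The last sum is nonnegative and vanishes for $P=P_y$. Hence $\Psi(\mu)=\Lambda(y)-\langle y,\mu\rangle$. It follows that the gradient of $\Psi$ along $L$ is $-y$, and that its Hessian is $-C^{-1}$.

The Hessian of $-h_\theta$ on $L$ is the quadratic form
$$Q(\xi)=\sum_i\sum_{g\in V_i}\xi_{ig}^2\left(\frac1{\mu_{ig}}-\frac{\theta}{1-\mu_{ig}}\right),$$
which is positive semidefinite by Lemma~\ref{lemConc}. Thus $R=C^{1/2}QC^{1/2}$ is a positive semidefinite operator on $L$. Its trace is the expectation of $Q(e_B-\mu)$. The entry $(i,g)$ of $e_B$ has variance $\mu_{ig}(1-\mu_{ig})$, so that
$$\operatorname{tr}R=\sum_i\sum_{g\in V_i}\big(1-\mu_{ig}-\theta\mu_{ig}\big)=m-\theta n<m-n+1.$$
Therefore at most $m-n$ eigenvalues of $R$ are $1$ or larger, and $I-R$ is positive definite on a subspace of dimension $n$. The Hessian of $\Phi$ is $Q-C^{-1}=-C^{-1/2}(I-R)C^{-1/2}$, and the lemma follows.
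\end{proof}

\begin{lemma}\label{lemPush}
Let $D$ be a closed disc of dimension at most $n-1$. Every continuous map $\psi:D\to U$ is homotopic in $U$ to a map into $U\cap Y_0$. The homotopy can be chosen so that points mapped to $Y_0$ do not move, and no point leaves a face of $Y$ containing its initial image.
\end{lemma}
\begin{proof}
We push the image out of the relative interiors of the thick faces, one face at a time, in order of decreasing dimension. Let $F$ be the current face, given by $V_1,\ldots,V_n$, and let $o$ be its barycentre. The current map, still called $\psi$, misses the relative interiors of the faces properly containing $F$. Hence the preimage of the relative interior of $F$ is open in $D$. Choose $\eta>0$ such that $\Phi\circ\psi<-1/M-3\eta$.

For $x\in F$, set
$$v(x)=\Phi\big(o+t(x-o)\big)+\varepsilon\sum_i\sum_{g\in V_i}\sqrt{x_{ig}}+\ell(x).$$
Here $t<1$ is close to $1$, $\varepsilon>0$ is small and $\ell$ is a small linear function, so that $|v-\Phi|<\eta$ on $F$. By Sard's theorem we can choose $\ell$ so that $v$ is a Morse function on the relative interior of $F$. The second term is concave, so Lemma~\ref{lemIndex} shows that every critical point of $v$ has index at least $n$.

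The first and third terms of $v$ have bounded gradients on $F$. The derivative of the second term in the direction $x-o$ is
$$\frac\varepsilon2\sum_i\sum_{g\in V_i}\Big(\sqrt{x_{ig}}-\frac{o_{ig}}{\sqrt{x_{ig}}}\Big),$$
which tends to $-\infty$ as $x$ approaches $\partial F$. So $v$ strictly decreases along the radial field $x-o$ in a collar of $\partial F$, and it has finitely many critical points. Using a cutoff function supported in this collar, take a smooth vector field which equals $x-o$ near $\partial F$, equals $-\nabla v$ outside the collar, and is a convex combination of the two in between.

The function $v$ decreases along the trajectories of this field. Each trajectory either reaches $\partial F$ radially in finite time or converges to a critical point. Let $\Sigma$ be the set of starting points of the second kind. It is a compact subset of the relative interior of $F$. It is also a finite union of stable manifolds, each of codimension at least $n$. Following each trajectory until it reaches $\partial F$ gives a deformation retraction of $F\setminus\Sigma$ onto $\partial F$ along which $v$ does not increase.

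Since $\dim D<n$, general position lets us make $\psi$ miss $\Sigma$ by an arbitrarily small perturbation, supported in the preimage of the relative interior of $F$. We keep $\Phi\circ\psi<-1/M-3\eta$ while doing so. We then apply the retraction, extended by the identity to the rest of the image. During this deformation $\Phi$ grows by less than $2\eta$, so the image stays in $U$. Only points in the relative interior of $F$ are moved, and they stay in $F$.
\end{proof}

\noindent
Let $X'$ be the union of the simplices $X_B$ with $B\notin A$. By the definition of $A$, there is $c>0$ such that $\|\varphi\|\geq c$ on $X'$.

\begin{lemma}\label{lemRound}
There is a continuous equivariant map $\rho:U\cap Y_0\to X'$ such that $\rho(\mu)_{ig}=0$ whenever $\mu_{ig}=0$.
\end{lemma}
\begin{proof}
Let $\delta=1/(nM^2)$. Let $\rho(\mu)$ be the matrix with entries $\max(\mu_{ig}-1+\delta,0)$, divided by the sum of these entries. This sum is positive on $Y_0$. As $\delta<1/2$, each row has at most one nonzero entry, so $\rho(\mu)\in X$.

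Suppose that $\rho(\mu)\notin X'$, that is, every $B$ with $\rho(\mu)\in X_B$ belongs to $A$. Let $P$ be the product of the rows of $\mu$. Under $P$ we have $\rho(\mu)\in X_B$ with probability at least $1-n\delta$, so $M\,P(A^c)\leq 1/M$. Moreover $H(P)=h_0(\mu)\geq h_\theta(\mu)$. Hence $\Phi(\mu)\geq-1/M$, and $\mu\notin U$.
\end{proof}

\noindent
Write $\R^{n-1}=E_0\oplus E_1$, where $E_0$ is the space of vectors fixed by $G$ and $E_1$ is its orthogonal complement. Let $\Ball$ be the unit ball of $E_0$. Let $j=\dim E_1$, and let $J$ be the join of $j+1$ copies of $G$. This is a $j$-dimensional, $(j-1)$-connected complex whose simplices are freely permuted by $G$. The space $Z=\Ball\times J$ has dimension $n-1$. The next lemma is a relative form of the Borsuk--Ulam theorem used in~\cite{Oza87,Vol96,Sar00}.

\begin{lemma}\label{lemBU}
Let $\chi:Z\to\R^{n-1}$ be continuous and equivariant. Assume that, for $y\in\partial\Ball$ and $z\in J$, the vector $\chi(y,z)$ is never a nonpositive multiple of $y$. Then $\chi$ has a zero.
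\end{lemma}
\begin{proof}
We use cohomology with coefficients in $\mathbb F_p$. The map $\chi$ is a section of the bundle $E_0\oplus\zeta$ over $\Ball\times(J/G)$, where $\zeta=J\times_GE_1$. This bundle is $\mathbb F_p$-orientable. The section does not vanish over $\partial\Ball$, so it pulls the Thom class back to a class in
$$H^{n-1}\big(\Ball\times(J/G),\,\partial\Ball\times(J/G)\big).$$
This class is zero if $\chi$ has no zero.

The straight-line homotopy from $\chi$ to the section $(y,z)\mapsto y$ has no zero over $\partial\Ball$. So the class is the cross product of a generator of $H^{\dim E_0}(\Ball,\partial\Ball)$ and the Euler class $e(\zeta)\in H^j(J/G)$. Now $E_1$ is a sum of nontrivial irreducible representations of an elementary abelian $p$-group. Its Euler class in $H^j(BG)$ is therefore a product of nonzero linear forms in a polynomial subalgebra of $H^*(BG)$, and is not zero. As $J$ is $(j-1)$-connected, the map $H^j(BG)\to H^j(J/G)$ is injective. Thus $e(\zeta)\neq0$, and the cross product is not zero.
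\end{proof}

\noindent
Assume now, for a contradiction, that $U$ contains every point of $Y$ fixed by $G$. In both cases (a) and (b), let $u_{ig}$ be the image under $\varphi$ of the vertex $(i,g)$ of $X$. Triangulate $\Ball$ so finely that each function $y\mapsto\langle y,u_{ig}\rangle$ varies by less than $c$ on each simplex. For a simplex $\tau$, set
$$V_i(\tau)=\{g\in[r]:\ \langle y,u_{ig}\rangle\geq0\mbox{ for some vertex $y$ of }\tau\}.$$
In case (a) we have $\Ball=\{\zero\}$ and $V_i(\tau)=[r]$. In case (b) the set $V_i(\tau)$ is nonempty because $\zero\in\conv(u_{i1},\ldots,u_{ir})$. These sets thus define a face $F(\tau)$ of $Y$. It is invariant under $G$ because the points of $\Ball$ are fixed, and $F(\tau')\subseteq F(\tau)$ when $\tau'\subseteq\tau$.

Send each vertex $y$ of the triangulation to the barycentre of $F(\{y\})$, and extend linearly over the simplices. This gives a map $\sigma:\Ball\to Y$ with $\sigma(\tau)\subseteq F(\tau)$ for all $\tau$. Its values are fixed by $G$, so they lie in $U$.

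We construct an equivariant homotopy $\Gamma:Z\times[0,1]\to U$ such that
$$\Gamma(y,z,0)=\sigma(y),\qquad\Gamma(y,z,1)\in Y_0,\qquad\Gamma(\tau\times J\times[0,1])\subseteq F(\tau).$$
The cells of $Z$ are the products of a simplex of $\Ball$ and a simplex of $J$. They have dimension at most $n-1$ and are freely permuted by $G$. We proceed by increasing dimension, choosing one cell $K$ in each orbit. Let $\tau$ be the first factor of $K$. The map $\Gamma$ is already defined on the disc $(K\times\{0\})\cup(\partial K\times[0,1])$. It sends this disc into $U\cap F(\tau)$, and its boundary $\partial K\times\{1\}$ into $Y_0$. Lemma~\ref{lemPush} deforms this map, within $U\cap F(\tau)$ and relative to the boundary, to a map into $Y_0$. This deformation is an extension of $\Gamma$ to $K\times[0,1]$ sending $K\times\{1\}$ into $Y_0$. We extend it to the orbit of $K$ by equivariance.

Let $\chi(y,z)=\varphi(\rho(\Gamma(y,z,1)))$. This map is equivariant and $\|\chi\|\geq c$ everywhere. In case (a), $\partial\Ball$ is empty. In case (b), let $y\in\partial\Ball$ lie in the simplex $\tau$. Then $\chi(y,z)$ is a convex combination of points $u_{ig}$ with $g\in V_i(\tau)$, so $\langle y,\chi(y,z)\rangle>-c$. Since $\|y\|=1$ and $\|\chi(y,z)\|\geq c$, the vector $\chi(y,z)$ is not a nonpositive multiple of $y$. In both cases Lemma~\ref{lemBU} gives a zero of $\chi$, which is the required contradiction.

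Hence, for every $M\geq2$, there is a distribution $P_M$ whose marginal $\mu_M$ is fixed by $G$ and satisfies
$$H(P_M)-M\,P_M(A^c)\geq h_\theta(\mu_M)-1/M.$$
The functions $H$ and $h_\theta$ are bounded independently of $M$, so $P_M(A^c)\to0$ as $M\to\infty$. Also $\theta\to1-1/n$. Any limit point $P$ of the sequence $(P_M)$ has the required properties.\qed

\begin{remark}\label{remMD}
The smallest thick faces are the $n$-cubes, and they correspond to the configurations with two points per colour of~\cite[Proposition 3.1]{MD13}. There, the colourful simplices containing $\zero$ are joined in pairs by paths. On such a cube, Lemma~\ref{lemIndex} says that $\Phi$ is concave, so the complement of $U$ is a convex set joining all these simplices. The larger faces carry the higher-dimensional analogues of the paths, and $\Phi\geq-1/M$ controls the entropy along them.
\end{remark}

\subsection{Proof of Theorem~\ref{thmPP}}\label{subsecPP}
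Suppose first that, in case (a) of Theorem~\ref{thmCol}, the group $G$ has order $r$ and permutes $[r]$ transitively. The only fixed point of $Y$ has all its entries equal to $1/r$. The value of $h_{1-1/n}$ at this point is $n\log r+(n-1)(r-1)\log(1-1/r)$. Therefore
\begin{equation}\label{eqCount}
|A|\geq r\,\beta_r^{\,n-1}.
\end{equation}

We apply this to the usual test map, which for affine $f$ is Sarkaria's construction~\cite{Sar92}. Take $n=N+1$. Let $W\subseteq\R^r$ be the hyperplane of vectors with sum zero, and let $w_g$ be the orthogonal projection on $W$ of the $g$th basis vector. For $\lambda\in X$, let $t_g$ be the sum of the $g$th column. When $t_g>0$, let $x_g$ be the point of the $N$-simplex with barycentric coordinates $\lambda_{ig}/t_g$. Define
\begin{equation}\label{eqTest}
\varphi(\lambda)=\sum_{g:\,t_g>0}t_g\,(f(x_g),1)\otimes w_g\ \in\ \R^{d+1}\otimes W\cong\R^{n-1}.
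\end{equation}
This map is continuous, and it is equivariant under all permutations of $[r]$. It vanishes exactly when all the $t_g$ equal $1/r$ and all the $f(x_g)$ coincide. So $B\in A$ if and only if the sets $\{i:B_i=g\}$ form a Tverberg partition, and $|A|=r!\,T(f)$.

If $r=p^\alpha$, identify $[r]$ with $G=(\mathbb Z/p)^\alpha$, acting by translations. No nonzero vector of $\R^{d+1}\otimes W$ is fixed, and~\eqref{eqCount} gives the first inequality of the theorem. The second one follows from
\begin{equation}\label{eqStirling}
\beta_r^{\,r-1}\geq\sqrt{2/r}\;(r-1)!\qquad(r\geq2).
\end{equation}
Equality holds in~\eqref{eqStirling} for $r=2$. For $r\geq3$, use $r!\leq\sqrt{2\pi r}\,(r/e)^re^{1/(12r)}$, and $\log(1+x)\leq x-x^2/2+x^3/3$ with $x=1/(r-1)$. They give
$$\frac{\beta_r^{\,r-1}}{(r-1)!}=\frac{r^r}{r!}\Big(1+\frac1{r-1}\Big)^{-(r-1)^2}\geq\frac{1}{\sqrt{2\pi r}}\exp\Big(\frac32-\frac1{12r}-\frac1{3(r-1)}\Big).$$
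The argument of the exponential exceeds $1.3$, and $e^{1.3}>\sqrt{4\pi}$.\qed

\subsection{Proof of Theorem~\ref{thmAff}}
Let $n=N+1$, and let the affine map $f$ be given by points $a_1,\ldots,a_n\in\R^d$. We first reduce to the case where every part of every Tverberg partition has at most $d+1$ points.

Suppose that $r$ disjoint subsets, with $t\leq N$ points in total, have intersecting convex hulls. Shrinking the subsets, we may assume that a common point is a convex combination of each of them with positive coefficients. The $t$ points are then smooth functions of the common point together with, for each subset, all but one of its points and all but one of its coefficients. These are $d+(t-r)(d+1)$ parameters, which is less than $td$. So such configurations form a null set. A small perturbation creates no new Tverberg partition, so we may assume that our configuration is outside this null set. If a part had more than $d+1$ points, {\cara}'s theorem would let us delete one of them, which is now impossible.

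The map~\eqref{eqTest} has the form required in case (b) of Theorem~\ref{thmCol}, with $u_{ig}=(a_i,1)\otimes w_g$ and $\sum_gu_{ig}=\zero$. Let an elementary abelian group $G$ of order $q$ act freely on the first $kq$ labels and fix the other $s$. Theorem~\ref{thmCol} provides a distribution $P$ on $A$ whose marginal $\mu$ is fixed by $G$.

Each row of $\mu$ is a convex combination of the uniform distributions on the orbits of $G$. A row concentrated on a fixed label contributes $0$ to $h_{1-1/n}$. A row uniform on an orbit of size $q$ contributes
$$\log q+\Big(1-\frac1n\Big)(q-1)\log\Big(1-\frac1q\Big)\geq\log\beta_q\geq0.$$
By Lemma~\ref{lemConc},
$$h_{1-1/n}(\mu)\geq\log\beta_q\cdot\sum_i\sum_{g\leq kq}\mu_{ig}.$$
The double sum is the expected number, under $P$, of points receiving one of the first $kq$ labels. The other $s$ parts contain at most $s(d+1)$ points, so this number is at least $n-s(d+1)=(r-1-s)(d+1)+1$. As $|A|=r!\,T(f)$, the first bound follows.

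For $k=1$ we have $r-1-s=q-1$ and $(q-1)!\geq(r-1)!\,r^{-s}$. Applying~\eqref{eqStirling} to $q$, and using $q\leq r$ and $d\geq1$, we get
$$\frac{\beta_q^{\,(q-1)(d+1)+1}}{r!}\geq\frac{((r-1)!)^d}{r}\;r^{-s(d+1)}\Big(\frac2r\Big)^{(d+1)/2}\geq((r-1)!)^d\,r^{-(s+1)(d+1)}.$$
This is the second bound.\qed

\subsection{Proof of Theorem~\ref{thmAsym}}
The upper bound is Sierksma's example. Baker, Harman and Pintz~\cite{BHP01} proved that the interval $[r-r^{0.525},r]$ contains a prime $q$ for all sufficiently large $r$. Theorem~\ref{thmAff} with $k=1$ and $s=r-q$ gives the lower bound. Since $d+1\leq2d$, it follows that
$$r^{-2(r^{0.525}+1)/(r-1)}\leq\frac{T(d,r)^{1/(d(r-1))}}{((r-1)!)^{1/(r-1)}}\leq1.$$
The left-hand side does not depend on $d$ and tends to $1$. Finally, $((r-1)!)^{1/(r-1)}=(1+o(1))\,r/e$.\qed

\section{Related results and the remaining gap}
\subsection{Colourful simplices spanned by orbits}
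For colours of size $q$, the existence of one colourful simplex containing $\zero$ implies the existence of $q$ of them~\cite[Corollary 3.2]{MD13}. When the colours are orbits of a group, inequality~\eqref{eqCount}, applied to the linear extension of the points, multiplies this count by $\beta_q^{\,N}$.

\begin{corollary}
Let an elementary abelian group $G$ of order $q$ act orthogonally on $\R^N$, $N\geq1$, without nonzero fixed vectors. If $\S_1,\ldots,\S_{N+1}$ are orbits of size $q$, then at least $q\,\beta_q^{\,N}$ choices of one point from each $\S_i$ contain $\zero$ in their convex hull.
\end{corollary}

\subsection{Minimum number of fair splittings of a necklace}
A {\em necklace} consists of $t$ atomless probability measures on $[0,1]$. A {\em fair splitting} among $q$ thieves cuts $[0,1]$ into intervals and distributes them so that every thief gets $1/q$ of every measure. Alon~\cite{Alo87} proved that $t(q-1)$ cuts suffice, and the necklace is {\em generic} if fewer cuts do not. For $q=p^\alpha$, a generic necklace was known to have at least $q\,(q/(\alpha+1))^{\lceil t(q-1)/2\rceil}$ fair splittings with $t(q-1)$ cuts~\cite{VZ93,Hel07}.

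\begin{corollary}\label{corNeck}
If $q$ is a prime power, the number of fair splittings of a generic necklace with $t(q-1)$ cuts is at least
$$q\,\beta_q^{\,t(q-1)}\;\geq\;(2/q)^{t/2}\;q\,((q-1)!)^t.$$
\end{corollary}
\begin{proof}
Take $r=q$ and $n=t(q-1)+1$. A point $\lambda\in X_B$ cuts $[0,1]$ into consecutive intervals of lengths $\lambda_{iB_i}$ and gives the $i$th interval to thief $B_i$. Let $m_g\in\R^t$ be the share of thief $g$. The map $\varphi(\lambda)=\sum_gm_g\otimes w_g\in\R^t\otimes W$ is continuous and equivariant, and its zeros are the fair splittings. By genericity, every zero lies in the relative interior of a simplex $X_B$, so distinct words of $A$ give distinct splittings. We conclude by~\eqref{eqCount} and~\eqref{eqStirling}.
\end{proof}

\noindent
The uniform measures on $t$ consecutive intervals of length $1/t$ form a generic necklace with exactly $q\,((q-1)!)^t$ such splittings. Corollary~\ref{corNeck} is thus optimal up to the factor $(q/2)^{t/2}$.

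\subsection{The remaining gap}
Our results settle the asymptotic form of Sierksma's conjecture, but not its exact form. For prime powers, the factor $(r/2)^{(d+1)/2}$ remains. For $r=3$, for instance, we know only that
$$\tfrac12\,(16/9)^{d+1}\leq T(d,3)\leq2^d.$$
For other values of $r$, the loss in Theorem~\ref{thmAff} depends on the distance from $r$ to the preceding prime power, because the proof extracts no entropy from the $s$ fixed labels.

\end{document}
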